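\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand\A{\mathbb A}
\newcommand\CC{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Gm{\mathbb G_{\mathrm m}}
\newcommand\Ql{\overline{\mathbb Q}_\ell}
\newcommand\cE{\mathcal E}
\newcommand\cH{\mathcal H}
\newcommand\der{\mathrm{der}}
\newcommand\Or{\mathrm O}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\GO{GO}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\GPin{GPin}
\DeclareMathOperator\Pin{Pin}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Ad{Ad}
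\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\WD{WD}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\tr{tr}

\title{Orthogonal root numbers of global parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the global root number of an automorphic representation of any
reductive group over a number field, taken in any orthogonal representation of
the $L$-group, equals $1$. The same holds for geometric $\ell$-adic Galois
representations, with no restriction on $\ell$ or on the ramification above it.
Both statements come from a product formula for Langlands's central characters.
We also prove the root number conjecture of Gross and Reeder, with the true
central character, for every irreducible representation of a $p$-adic group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A self-dual $L$-function is expected to satisfy a functional equation whose sign
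is a product of local root numbers. For $L$-functions of symplectic type, such as
that of an elliptic curve, both signs occur. For those of orthogonal type the
sign should always be $+1$, although the local factors need not be.

The first general theorem of this kind is due to Fr\"ohlich and Queyrut
\cite{FQ} and concerns Artin representations. Deligne \cite{Del} explained it
by showing that the local root numbers are, up to an elementary factor, the local
invariants of one Brauer class. This explanation needs a global representation
with complex coefficients, which is lacking in the two settings of most interest.

For a motive the global representation is $\ell$-adic, and above $\ell$ and
$\infty$ it differs from the representation that defines the root number. Saito
\cite{Sai} treated orthogonal motives of even weight, making the comparison at a
large prime of good reduction. For an automorphic representation there is in
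general no global representation at all. The automorphic question was studied by
Prasad and Ramakrishnan \cite{PR99}. It was answered by Lapid \cite{Lap} for the
standard $L$-functions of generic representations of symplectic and split
orthogonal groups, and by Arthur \cite[Theorem~1.5.3]{Art} for Rankin--Selberg
products of two self-dual representations of the same type.

The goal of this article is to settle the question for all reductive groups and
all representations of their $L$-groups. Let $K$ be a number field and $G$ a
connected reductive $K$-group with center~$Z$. We consider families
$(\varphi_v)$ of local parameters $\varphi_v\colon W_v\to{}^LG$, one for each
place of $K$, coming from three sources.
\begin{enumerate}
\item An automorphic representation $\pi$ of $G(\A)$. Here $\varphi_v$ is the
parameter of $\pi_v$ defined by Fargues and Scholze \cite{FS} at finite places
and by Langlands \cite{LanR} at infinite places.
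\item A geometric representation $\rho\colon\Gamma_K\to{}^LG(\Ql)$, together
with archimedean parameters that match its Hodge--Tate cocharacters and complex
conjugations (Section~\ref{sec:galois}).
\item A product of families of the first two kinds, for a product of groups.
\end{enumerate}
We call such families \emph{arithmetic}. Write $\omega$ for the local root number.

\begin{theoremx}\label{thmA}
Let $(\varphi_v)$ be an arithmetic family and let $r\colon{}^LG\to\GO(V)$ be a
representation by orthogonal similitudes such that every $r\circ\varphi_v$ lands
in $\Or(V)$. Then
\[
\prod_v\omega(r\circ\varphi_v)=1.
\]
\end{theoremx}

The hypothesis on $r\circ\varphi_v$ is automatic when $r$ is orthogonal. We
allow similitudes in order to include half-integral Tate twists, which are
automorphic representations of $\GL_1$. The representation $\pi$ need not be
cuspidal, tempered, generic or algebraic, and $G$ need not be quasi-split. For
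an orthogonal Galois representation the archimedean parameters can be dispensed
with (Corollary~\ref{cor:galois}). In particular, the local root numbers of the
even-degree $\ell$-adic cohomology of a smooth projective variety have product
$1$, for every~$\ell$.

What replaces the missing global representation is a global character.
Langlands attached to each local parameter $\varphi_v$ a character
$\chi_{\varphi_v}$ of $Z(K_v)$.

\begin{theoremx}\label{thmB}
For every arithmetic family, the character $\bigotimes_v\chi_{\varphi_v}$ of
$Z(\A)$ is trivial on~$Z(K)$.
\end{theoremx}

For automorphic families this follows quickly from \cite{FS}. For Galois
families it is a prediction of Langlands reciprocity. We prove it without
assuming Hodge symmetry or the existence of a geometric lift to a group with
connected center.

The link between central characters and orthogonal root numbers is local. It
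was conjectured by Gross and Reeder \cite[Conjecture~8.3]{GR} and proved for
tempered parameters by Schwein \cite{Sch}, whose article is our starting point.
Schwein left open the version that involves the central character of an actual
representation. We prove that version too. It cannot be reduced to the tempered
statement by inspection, since Fargues--Scholze parameters are often unbounded.
Below, $\varphi_0(w)=1\rtimes w$, and $z_r$ is the central element of order at
most two defined in Section~\ref{sec:local}.

\begin{theoremx}\label{thmC}
Let $G$ be a connected reductive group over a local field $k$ of characteristic
zero and let $r\colon{}^LG\to\Or(V)$ be an orthogonal representation. Every
irreducible admissible representation $\pi$ of $G(k)$, with parameter
$\varphi_\pi$ and central character $\chi_\pi$, satisfies
\[
\omega(r\circ\varphi_\pi)=\omega(r\circ\varphi_0)\,\chi_\pi(z_r).
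\]
\end{theoremx}

These results have two limits. First, Theorem~\ref{thmA} evaluates the constant
in a functional equation but does not establish that equation. Second, the
motivation of \cite{GR} and \cite{Sch} is the formal degree conjecture of Hiraga,
Ichino and Ikeda \cite{HII}, on which there has been recent progress, for
instance \cite{Tak}. I have not been able to prove that conjecture.
Theorem~\ref{thmC} determines the root number of the $\gamma$-factor occurring in
it and says nothing about its absolute value.

Several ingredients of the proofs are borrowed. The local input is Deligne's
theorem, which we phrase through spinor norms in Section~\ref{sec:spin}. Its
relation to spin lifting and central characters was explored in \cite{PR95,GR,Sch}.
Section~\ref{sec:cc} gives a short proof of Schwein's formula for arbitrary
parameters. Section~\ref{sec:coh} proves Theorem~\ref{thmB}, using the lifting
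theorems of Tate, Wintenberger and Conrad as presented by Patrikis \cite{Pat}.
Section~\ref{sec:synth} deduces Theorem~\ref{thmA}. The deduction rests on one
observation: when $Z$ is connected, the spinor norm sees only the abelianization
of a parameter, and by Theorem~\ref{thmB} the abelianization is global.

\subsection{Notational conventions}
All fields have characteristic zero. For a local or global field $F$ we write
$\Gamma_F$ and $W_F$ for its Galois and Weil groups, and we abbreviate
$\Gamma_{K_v}$ and $W_{K_v}$ to $\Gamma_v$ and $W_v$. Reciprocity maps send
uniformizers to geometric Frobenius elements. We use them to identify characters
of Weil groups with characters of $K_v^\times$ or of $\A^\times/K^\times$, and we
normalize all Langlands correspondences accordingly.

We use the finite form ${}^LG=\widehat G\rtimes\Gal(E/F)$, where $E$ is any
finite Galois extension splitting~$G$. Representations of ${}^LG$ are algebraic.
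A \emph{parameter} is a continuous homomorphism from a Weil group to
${}^LG(\CC)$ lying over $\Gal(E/F)$. We require neither boundedness nor
semisimplicity. Monodromy operators are omitted, which is justified by
Lemma~\ref{lem:monodromy}. When $\ell$-adic coefficients occur we fix an
isomorphism $\Ql\simeq\CC$.

For a representation $R$ of a local Weil group,
$\omega(R)=\varepsilon(\frac12,R,\psi)$, computed with the self-dual measure
\cite{Tate}. Over $K$ the characters $\psi$ are the components of one character
of $\A/K$, which we take to be $x\mapsto e^{2\pi ix}$ at the real places. The
global product does not depend on this choice.

We use the following theorem of Rajan \cite{Raj}, which extends work of Tate,
Langlands and Labesse: the measurable cohomology group $H^2(W_F,\widehat T)$
vanishes for every $F$-torus~$T$. Consequently a continuous homomorphism from
$W_F$ to a complex Lie group lifts continuously through any extension of that
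group by $\CC^\times$ that is central, and a parameter lifts through any
surjection of $L$-groups whose kernel is a torus.

\section{Spinor norms}\label{sec:spin}

In this section we extend Deligne's formula to all orthogonal representations
of a local Weil group.

\subsection{The Clifford group}
Let $(V,Q)$ be a complex quadratic space. In its Clifford algebra, where
$v^2=Q(v)$, let $\GPin(V)$ be the group generated by $\CC^\times$ and the
anisotropic vectors. Sending a vector to its reflection gives a central extension
\[
1\to\CC^\times\to\GPin(V)\to\Or(V)\to1.
\]
The \emph{spinor norm} is the character $N$ of $\GPin(V)$ with $N(v)=Q(v)$ on
vectors and $N(c)=c^2$ on scalars. Its kernel is $\Pin(V)$.

\begin{lemma}\label{lem:iota}
Suppose $V=(L\oplus L^\vee)\perp V'$ with $L$ and $L^\vee$ isotropic. The
embedding $\GL(L)\to\Or(V)$ lifts to a homomorphism
$\iota\colon\GL(L)\to\GPin(V)$ with $N\circ\iota=\det$, whose image commutes
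with $\GPin(V')$.
\end{lemma}

\begin{proof}
The preimage of $\GL(L)$ in $\GPin(L\oplus L^\vee)$ acts on the spinor module
$\bigwedge L$ and preserves the line spanned by~$1$. Let $\iota(g)$ be the lift
of $g$ fixing~$1$. It is even, so it commutes with~$V'$. Let $e\in L$ and
$f\in L^\vee$ be members of dual bases, so that $ef+fe=1$. The lift of the
element scaling $e$ by $t$ is $t\,ef+fe$, whose spinor norm is
$(t\,ef+fe)(t\,fe+ef)=t$. Hence $N\circ\iota=\det$ on a maximal torus, and
therefore everywhere.
\end{proof}

\subsection{Deligne's theorem}
Let $k$ be a local field and $R\colon W_k\to\Or(V)$ a continuous homomorphism.
Choose a lift $\widetilde R\colon W_k\to\GPin(V)$ and put
\[
s(R)=(N\circ\widetilde R)(-1)\in\{\pm1\}.
\]
Another lift changes $N\circ\widetilde R$ by the square of a character, so
$s(R)$ is well defined. A character of $k^\times$ is a square exactly when it is
trivial on~$-1$. Thus $s(R)=1$ if and only if $R$ lifts to $\Pin(V)$.

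For bounded $R$, the obstruction to lifting to $\Pin(V)$ is the second
Stiefel--Whitney class. In that case the next statement is Deligne's theorem
\cite[Proposition~5.2]{Del}; see also \cite[Section~3.4]{Sch}.

\begin{proposition}\label{prop:deligne}
Every continuous $R\colon W_k\to\Or(V)$ satisfies $\omega(R)=s(R)\,\omega(\det R)$.
\end{proposition}

\begin{proof}
We induct on $\dim V$. Suppose first that no nonzero isotropic subspace is
stable. Then $U\cap U^\perp=0$ for every stable subspace $U$, so $V$ is an
orthogonal sum of irreducible self-dual representations. An irreducible
representation of $W_k$ is the twist of a bounded one by a real power of the
norm, and self-duality forces that power to be zero. So $R$ is bounded and
Deligne's theorem applies.

Now let $L\neq0$ be stable and isotropic, and let $R'$ be the representation on
$V'=L^\perp/L$. Choose a decomposition as in Lemma~\ref{lem:iota}. The preimage
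in $\GPin(V)$ of the stabilizer of $L$ is the semidirect product of a unipotent
group and the preimage of $\GL(L)\times\Or(V')$. Projection onto the second
factor preserves~$N$. Hence $s(R)$ can be computed from the associated graded
representation, and Lemma~\ref{lem:iota} gives
\[
s(R)=(\det L)(-1)\,s(R').
\]
On the other hand,
$\omega(R)=\omega(L)\,\omega(L^\vee)\,\omega(R')=(\det L)(-1)\,\omega(R')$ and
$\det R=\det R'$. The claim for $R$ follows from the claim for~$R'$.
\end{proof}

The following lemma is well known; compare \cite[Section~2.3]{GR}.

\begin{lemma}\label{lem:monodromy}
Let $k$ be nonarchimedean. The root number of an orthogonal Weil--Deligne
representation $(R,X)$ equals $\omega(R)$.
\end{lemma}

\begin{proof}
Let $I$ be the inertia group, $\Phi$ a geometric Frobenius, and $q$ the size of
the residue field. The quotient of the two root numbers is the determinant of
$-q^{-1/2}\Phi$ on $V^I/\ker X$. Since $X$ is skew, the form
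$\langle x,Xy\rangle$ is symplectic on this space. The operator
$-q^{-1/2}\Phi$ preserves the form, so its determinant is~$1$.
\end{proof}

\section{Central characters}\label{sec:cc}

\subsection{Langlands's construction}\label{sec:constr}
For a torus $T$ over a local field, Langlands \cite{LanT} identifies
$H^1(W_k,\widehat T)$ with the group of continuous characters of~$T(k)$. Over
$K$ he constructs a surjection from $H^1(W_K,\widehat T)$ to the characters of
$T(\A)/T(K)$. These maps are functorial in $T$ and compatible with localization
and with Shapiro's lemma.

Now let $G$ be reductive over a local or global field~$F$. By
\cite[Lemma~3.2]{MS}, the module $X^*(Z)$ is the quotient of a
$\Gal(E/F)$-lattice by a free $\Z[\Gal(E/F)]$-module. So $Z$ embeds in a torus
$Z_1$ for which $D=Z_1/Z$ is a power of $\Res_{E/F}\Gm$. We fix such an embedding
and put $G_1=(G\times Z_1)/Z$. Then:
\begin{itemize}
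\item ${}^LG_1\to{}^LG$ is surjective with kernel $\widehat D$;
\item $\widehat G_1^{\der}$ is simply connected;
\item ${}^LG_1/\widehat G_1^{\der}={}^LZ_1$.
\end{itemize}
We call the image in ${}^LZ_1$ of a homomorphism to ${}^LG_1$ its
\emph{abelianization}.

Given a local parameter $\varphi$ for $G$, lift it to a parameter $\varphi_1$
for~$G_1$. The abelianization of $\varphi_1$ defines a character
$\chi_{\varphi_1}$ of $Z_1(k)$, and $\chi_\varphi$ is by definition its
restriction to~$Z(k)$. It is independent of all choices \cite[10.1]{Bor}.

\begin{lemma}\label{lem:FS}
Every irreducible admissible representation $\pi$ of $G(k)$ satisfies
$\chi_{\varphi_\pi}=\chi_\pi$.
\end{lemma}

\begin{proof}
For archimedean $k$ this is part of the Langlands classification
\cite{LanR}, \cite[10.3]{Bor}. For nonarchimedean $k$, choose an irreducible
representation $\pi_1$ of $G_1(k)$ whose restriction contains~$\pi$. We use two
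parts of \cite[Theorem~I.9.6]{FS}. The first says that parameters are compatible
with restriction along homomorphisms inducing an isomorphism of adjoint groups,
so that $\varphi_{\pi_1}$ lifts $\varphi_\pi$. The second says that they are
compatible with central characters, so that the abelianization of
$\varphi_{\pi_1}$ is the parameter of $\chi_{\pi_1}$. Now restrict to $Z(k)$.
\end{proof}

\subsection{The local formula}\label{sec:local}
Let $r\colon{}^LG\to\Or(V)$ be orthogonal. Let $\widehat T$ be the maximal torus
of the pinning of $\widehat G$, dual to a maximal torus $T$ of the quasi-split
inner form. Choose one weight from each pair $\pm\lambda$ of nonzero weights of
$r$, and call the resulting set $\Lambda^+$. Viewing weights as cocharacters of
$T$, and writing $m(\lambda)$ for their multiplicities, put
\[
z_r=\prod_{\lambda\in\Lambda^+}\lambda(-1)^{m(\lambda)}.
\]
This is the element used in \cite{Sch}. It does not depend on $\Lambda^+$,
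which need not be Galois-stable.

\begin{proposition}\label{prop:local}
The element $z_r$ lies in $Z(k)$, and every parameter $\varphi$ satisfies
\[
\omega(r\circ\varphi)=\omega(r\circ\varphi_0)\,\chi_\varphi(z_r).
\]
\end{proposition}

\begin{proof}
Pulling $r$ back to ${}^LG_1$ does not change $z_r\in T$, and $Z=Z_1\cap T$. So
we may assume that $Z$ is a torus and $\widehat G^{\der}$ is simply connected.
As $\widehat G$ is connected, $r\circ\varphi$ and $r\circ\varphi_0$ have the same
determinant. By Proposition~\ref{prop:deligne} it is enough to compare their
invariants~$s$.

Let $\cE$ be the pullback of $\GPin(V)$ to ${}^LG$ and let $\cE_0$ be the
preimage of $\widehat G$. The derived group of $\cE_0$ maps isomorphically onto
$\widehat G^{\der}$, since the latter is simply connected. Hence the torus
$\widehat S=\cE_0/\cE_0^{\der}$, on which $\Gal(E/k)$ acts by conjugation, sits
in an exact sequence
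\[
1\to\CC^\times\to\widehat S\to\widehat Z\to1.
\]
Dually we get an exact sequence of $k$-tori $1\to Z\to S\to\Gm\to1$. The spinor
norm is an invariant character of $\widehat S$, that is, a $k$-cocharacter $n$
of~$S$. Its image in $\Gm$ is the squaring map, so $n(-1)\in Z(k)$.

Lift $\varphi$ and $\varphi_0$ to homomorphisms $\widetilde\varphi$ and
$\widetilde\varphi_0$ into~$\cE$. The function
$\widetilde\varphi(w)\widetilde\varphi_0(w)^{-1}$ defines a cocycle with values
in $\widehat S$ that lifts the abelianization of~$\varphi$. The corresponding
character $\widetilde\chi$ of $S(k)$ therefore extends $\chi_\varphi$, and
\[
(N\circ\widetilde\varphi)/(N\circ\widetilde\varphi_0)=\widetilde\chi\circ n .
\]
Evaluating at $-1$ gives $s(r\circ\varphi)=s(r\circ\varphi_0)\,\chi_\varphi(n(-1))$.

It remains to see that $n(-1)=z_r$. Let $\widetilde T\subset\cE_0$ be the
preimage of $\widehat T$, and let $L\subset V$ be the sum of the weight spaces
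indexed by~$\Lambda^+$. By Lemma~\ref{lem:iota}, an element $x\in\widetilde T$
over $t\in\widehat T$ has image $e(x)\,\iota(t|_L)$ in $\GPin(V)$, for a
character $e$ of~$\widetilde T$. Taking spinor norms,
\[
n=2e+\sum_{\lambda\in\Lambda^+}m(\lambda)\lambda\qquad\text{in }X^*(\widetilde T).
\]
The tori $S$ and $T$ embed in $X^*(\widetilde T)\otimes\Gm$, compatibly on~$Z$.
Evaluating the displayed identity at $-1$ in this torus gives $n(-1)=z_r$.
\end{proof}

Theorem~\ref{thmC} follows from Proposition~\ref{prop:local} and
Lemma~\ref{lem:FS}.

\section{Coherent families}\label{sec:coh}

We return to the number field $K$ and prove Theorem~\ref{thmB}. An unramified
parameter has an unramified lift to ${}^LG_1$. So if almost all $\varphi_v$ are
unramified, then $\bigotimes_v\chi_{\varphi_v}$ is a continuous character
of~$Z(\A)$.

\begin{definition}
A family $(\varphi_v)$ is \emph{coherent} if almost all $\varphi_v$ are
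unramified and $\bigotimes_v\chi_{\varphi_v}$ is trivial on~$Z(K)$.
\end{definition}

A product of coherent families is coherent. So it suffices to treat families of
the first two kinds.

\subsection{Automorphic representations}
The Fargues--Scholze correspondence is compatible with parabolic induction and
is the usual one for tori \cite[Theorem~I.9.6]{FS}. Hence it assigns to an
unramified representation its Satake parameter, and almost all parameters of an
automorphic representation $\pi$ are unramified. By Lemma~\ref{lem:FS},
$\bigotimes_v\chi_{\varphi_v}$ is the central character of $\pi$, which is
trivial on $Z(K)$. The family is therefore coherent.

\subsection{Local parameters of a Galois representation}\label{sec:galois}
Let $\rho\colon\Gamma_K\to{}^LG(\Ql)$ be a continuous homomorphism over
$\Gal(E/K)$. We assume that $\rho$ is \emph{geometric}: unramified almost
everywhere and de Rham above~$\ell$. At a finite place $v$, let $\varphi_v$ be
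the Weil-group part of the Weil--Deligne parameter of $\rho|_{\Gamma_v}$. It is
defined by Grothendieck's monodromy theorem if $v\nmid\ell$ and by Fontaine's
functor \cite{Fon} if $v\mid\ell$. Both constructions are tensor functors, so
they commute with homomorphisms of $L$-groups.

Each embedding $\sigma\colon E\to\Ql\simeq\CC$ determines the Hodge--Tate
cocharacter $\mu_\sigma$ of $\rho|_{\Gamma_E}$, a conjugacy class of cocharacters
of~$\widehat G$. We give the cyclotomic character weight~$+1$. Since
$\pi_1(\widehat G)=X^*(Z)$, the class $\mu_\sigma$ defines a character of~$Z_E$.
For an embedding $\tau\colon K\to\CC$ with extension $\sigma$ to $E$, put
\[
\alpha_\tau(z)=\sigma(\mu_\sigma(z)),\qquad z\in Z(K).
\]
This is independent of the extension, because $\mu_{\sigma g}=g^{-1}\mu_\sigma$
for $g\in\Gal(E/K)$. Each $\tau$ induces both a place above $\ell$ and an
infinite place. In either case we write $\tau\mid v$.

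Let $v$ be infinite. Identify $\overline K_v$ with $\CC$, and let
$\sigma\colon E\to\CC$ be the resulting embedding. For real $v$ write
$W_v=\CC^\times\sqcup\CC^\times j$ with $j^2=-1$, and let $c_v$ be complex
conjugation. The following is the recipe of Hodge theory; compare
\cite[4.4]{Tate} and \cite[Section~3.2]{BG}.

\begin{definition}
A parameter $\varphi_v$ \emph{matches} $\rho$ if:
\begin{enumerate}
\item $\varphi_v(x)=\mu(x)\mu'(\bar x)$ for $x\in\CC^\times$, where $\mu$ and
$\mu'$ are commuting cocharacters in the classes $\mu_\sigma$ and
$\mu_{\bar\sigma}$;
\item when $v$ is real, $\mu(-1)\varphi_v(j)$ is $\widehat G$-conjugate to
$\rho(c_v)$.
\end{enumerate}
\end{definition}

A family of the second kind consists of the $\varphi_v$ above at the finite
places and any matching parameters at the infinite places.

\subsection{Lifting}
We use two facts about a surjection $H'\to H$ of connected reductive groups over
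$\Ql$ whose kernel is a central torus \cite[Sections~2.1 and~3.2]{Pat}.
\begin{itemize}
\item A continuous homomorphism to $H(\Ql)$ from the Galois group of a number
field lifts continuously to $H'(\Ql)$.
\item A de Rham homomorphism to $H(\Ql)$ from the Galois group of an $\ell$-adic
field has a de Rham lift.
\end{itemize}
The global lift is not claimed to be geometric, and we will not need it to be.

\begin{lemma}\label{lem:lift}
The representation $\rho$ has a continuous lift
$\rho_1\colon\Gamma_K\to{}^LG_1(\Ql)$. For each $v\mid\ell$, the restriction
$\rho|_{\Gamma_v}$ has a de Rham lift to ${}^LG_1(\Ql)$.
\end{lemma}

\begin{proof}
Write $\Delta=\Gal(E/K)$. By construction $\widehat D=A^\Delta$ for a torus $A$,
with $\Delta$ permuting the factors. Let $H'$ be the quotient of $\widehat G_1$
by all the factors but one. It is a central extension of $\widehat G$ by~$A$.

Sending an element to the tuple of its $\Delta$-translates gives homomorphisms
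\[
{}^LG_1\to H'^{\Delta}\rtimes\Delta,\qquad
{}^LG\to\widehat G^{\Delta}\rtimes\Delta .
\]
The first is an isomorphism on the kernels $A^\Delta$ of the two projections.
So ${}^LG_1$ is the fiber product of ${}^LG$ and $H'^\Delta\rtimes\Delta$ over
$\widehat G^\Delta\rtimes\Delta$.

By the nonabelian Shapiro lemma, conjugacy classes of homomorphisms
$\Gamma_K\to H'^\Delta\rtimes\Delta$ over $\Delta$ correspond to conjugacy classes
of homomorphisms $\Gamma_E\to H'$, and likewise for~$\widehat G$. A lift of
$\rho|_{\Gamma_E}$ to $H'$ therefore produces a lift of~$\rho$. Locally the same
argument applies, with the fields $E_w$ for $w\mid v$ in place of~$E$. It
preserves the de Rham property, which can be checked on an open subgroup.
\end{proof}

\subsection{Tori}
Langlands's construction for tori also works with coefficients in $\Ql^\times$
\cite{Bir}. It attaches to a continuous cocycle
$\theta\colon\Gamma_K\to\widehat T(\Ql)$ a continuous character $\xi_\theta$ of
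$T(\A)/T(K)$, whose component at $v$ is attached in the same way to
$\theta|_{\Gamma_v}$. Suppose that $v$ is infinite, or that $v$ is finite and
$\theta$ is trivial on an open subgroup of inertia. Then this component is the
character attached to the complex parameter $\theta|_{W_v}$.

\begin{lemma}\label{lem:tori}
Let $T$ be a $K$-torus split by $E$, let $v\mid\ell$, and let
$\theta\colon\Gamma_v\to\widehat T(\Ql)$ be a de Rham cocycle with Weil--Deligne
parameter $\WD(\theta)$. Then for $z\in T(K)$,
\[
\chi_{\WD(\theta)}(z)=\xi_\theta(z)\prod_{\tau\mid v}\alpha_\tau(z)^{-1},
\]
where $\alpha_\tau$ is formed from the Hodge--Tate cocharacters of~$\theta$.
\end{lemma}

\begin{proof}
We prove the identity on all of $T(K_v)$, extending each $\alpha_\tau$ by
continuity. Both sides are multiplicative in $\theta$ and functorial in the
$K_v$-torus~$T$. Let $L/K_v$ be a finite Galois extension splitting~$T$.

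The identity holds if all Hodge--Tate cocharacters vanish, for then $\theta$ is
trivial on an open subgroup of inertia and $\WD(\theta)=\theta|_{W_v}$. It also
holds for $T=\Res_{L/K_v}\Gm$. Indeed, Shapiro's lemma turns it into the standard
formula
\[
\WD(\eta)(x)=\eta(x)\prod_{\sigma\colon L\to\Ql}\sigma(x)^{-k_\sigma},
\qquad x\in L^\times,
\]
for a de Rham character $\eta$ of $\Gamma_L$ with weights $k_\sigma$.

In general, choose for each $\tau\colon K_v\to\Ql$ one extension $\sigma$ to~$L$.
The character $\mu_\sigma\in X^*(T)$ defines a map $T\to\Res_{L/K_v}\Gm$. Along
the dual map, push forward the cocycle of a Lubin--Tate character with weight $1$
at $\sigma$ and weight $0$ at the other embeddings. The resulting cocycle
$\theta_\tau$ satisfies the identity. It has the same Hodge--Tate cocharacters as
$\theta$ at the extensions of $\tau$, and trivial ones elsewhere. So
$\theta\cdot\prod_\tau\theta_\tau^{-1}$ has trivial Hodge--Tate cocharacters, and
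the identity for $\theta$ follows.
\end{proof}

The archimedean counterpart is simpler. For a real torus $T$ and $\mu\in X^*(T)$,
the parameter
\begin{equation}\label{eq:real}
x\mapsto\mu(x)\,(c\mu)(\bar x),\qquad j\mapsto\mu(-1)\rtimes c
\end{equation}
corresponds to the restriction of $\mu$ to $T(\R)$. This is Shapiro's lemma when
$T=\Res_{\CC/\R}\Gm$ and $\mu$ is the tautological character. The general case
follows by functoriality along the map $T\to\Res_{\CC/\R}\Gm$ defined by~$\mu$.

\subsection{The product formula}

\begin{proposition}\label{prop:coh}
The family attached to a geometric $\rho$ and matching archimedean parameters is
coherent.
\end{proposition}

\begin{proof}
Let $\rho_1$ be a global lift as in Lemma~\ref{lem:lift}, let $\theta$ be its
abelianization, and let $\xi=\bigotimes_v\xi_v$ be the associated $\ell$-adic
character of $Z_1(\A)/Z_1(K)$. Fix $z\in Z(K)$. We claim that
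\begin{equation}\label{eq:compare}
\chi_{\varphi_v}(z)=\xi_v(z)\cdot
\begin{cases}
1 & v\nmid\ell\infty,\\[2pt]
\prod_{\tau\mid v}\alpha_\tau(z)^{-1} & v\mid\ell,\\[2pt]
\prod_{\tau\mid v}\alpha_\tau(z) & v\mid\infty.
\end{cases}
\end{equation}
Granting this, take the product over all~$v$. Each $\alpha_\tau(z)$ occurs once
with each exponent, and $\prod_v\xi_v(z)=1$. This proves the proposition, and it
remains to check the claim.

\emph{Finite places prime to $\ell$.} The Weil--Deligne parameter of
$\rho_1|_{\Gamma_v}$ lifts that of $\rho|_{\Gamma_v}$. Its monodromy operator is
nilpotent, hence lies in the Lie algebra of $\widehat G_1^{\der}$. So its
abelianization is $\theta|_{W_v}$, which gives~\eqref{eq:compare}.

\emph{Places above $\ell$.} Choose a de Rham lift $\rho'$ of $\rho|_{\Gamma_v}$,
with abelianization~$\theta'$. It differs from $\rho_1|_{\Gamma_v}$ by a cocycle
with values in $\widehat D$. Thus $\xi_{\theta'}/\xi_v$ factors through $D(K_v)$,
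and $\xi_{\theta'}(z)=\xi_v(z)$. The Weil--Deligne parameter of $\rho'$ lifts
$\varphi_v$ and has abelianization $\WD(\theta')$. The Hodge--Tate cocharacters of
$\rho'$ lift those of $\rho$, so the characters of $Z_1$ they define restrict to
the $\mu_\sigma$ on~$Z$. Now apply Lemma~\ref{lem:tori} to~$\theta'$.

\emph{Complex places.} Put $\mu$ and $\mu'$ in one maximal torus of $\widehat G$
and lift them to cocharacters $\mu_1$ and $\mu_1'$ of its preimage in
$\widehat G_1$. Then $x\mapsto\mu_1(x)\mu_1'(\bar x)$ lifts $\varphi_v$. The value
at $z$ of its central character is $\alpha_\tau(z)\alpha_{\bar\tau}(z)$, while
$\xi_v=1$.

\emph{Real places.} Put $c'=\mu(-1)\varphi_v(j)$. The relations in $W_v$ give
$\Ad(c')\mu=\mu'$. Since $c'$ is conjugate to $\rho(c_v)$, it has a lift $c_1$
that is $\widehat G_1$-conjugate to $\rho_1(c_v)$. In particular $c_1^2=1$. Choose
a lift $\mu_1$ of $\mu$ and set $\mu_1'=\Ad(c_1)\mu_1$. Both lie in the preimage of
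a maximal torus containing $\mu$ and $\mu'$, so they commute. Define
\[
\varphi_1(x)=\mu_1(x)\mu_1'(\bar x),\qquad\varphi_1(j)=\mu_1(-1)\,c_1 .
\]
Then $\varphi_1(j)^2=\varphi_1(-1)$ and
$\varphi_1(j)\varphi_1(x)\varphi_1(j)^{-1}=\varphi_1(\bar x)$, so $\varphi_1$ is a
parameter lifting~$\varphi_v$. Its abelianization is the product of two cocycles:
the cocycle \eqref{eq:real} attached to the image of $\mu_1$, and a cocycle
cohomologous to $\theta|_{\Gamma_v}$. Their characters take the values
$\alpha_\tau(z)$ and $\xi_v(z)$ at~$z$.
\end{proof}

This completes the proof of Theorem~\ref{thmB}.

\section{Synthesis}\label{sec:synth}

\subsection{Proof of Theorem~\ref{thmA}}
We prove the theorem for every coherent family, which suffices by
Theorem~\ref{thmB}. The first step is to make the abelianization global.

\begin{lemma}\label{lem:global}
Let $(\varphi_v)$ be coherent. There are a global parameter
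$\theta\colon W_K\to{}^LZ_1$ and lifts $\varphi_{1,v}\colon W_v\to{}^LG_1$ of
conjugates of the $\varphi_v$ such that, for every $v$, the abelianization of
$\varphi_{1,v}$ is $\theta|_{W_v}$.
\end{lemma}

\begin{proof}
The group $Z(\A)/Z(K)$ is a closed subgroup of $Z_1(\A)/Z_1(K)$. So
$\bigotimes_v\chi_{\varphi_v}$ extends to a continuous character $\chi_1$ of the
larger group. By Langlands's theorem $\chi_1$ comes from some~$\theta$.

Take any lift of $\varphi_v$. Its central character differs from $\chi_{1,v}$ by
a character of $Z_1(K_v)/Z(K_v)$. This quotient is an open subgroup of $D(K_v)$,
so the character extends to $D(K_v)$. Twisting the lift by the corresponding
$\widehat D$-valued cocycle, we obtain a lift with central character $\chi_{1,v}$.
Its abelianization is $\widehat Z_1$-conjugate to $\theta|_{W_v}$, and conjugating
by $\widehat G_1$ makes the two equal.
\end{proof}

Conjugating $\varphi_v$ changes $r\circ\varphi_v$ by a similitude, which is a
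scalar times an isometry. This affects neither the hypothesis nor the conclusion
of the theorem. So we may replace $G$ by $G_1$. We may thus assume that
$\widehat G^{\der}$ is simply connected and that the abelianization of each
$\varphi_v$ is the restriction of one parameter $\theta\colon W_K\to{}^LZ$.

Let $m\colon{}^LG\to\CC^\times$ be the similitude factor of $r$, and let $\cH$ be
its kernel. Then $r(\cH)\subseteq\Or(V)$, and every $\varphi_v$ lands in~$\cH$.
The characters $m$ and $\det r$ are trivial on $\widehat G^{\der}$, so they can be
composed with~$\theta$. The id\`ele class character $m\circ\theta$ is trivial at
every place, hence trivial. Therefore $\theta$ lands in $\cH/\widehat G^{\der}$,
and $\eta=\det r\circ\theta$ is an id\`ele class character of order at most two
with $\eta_v=\det(r\circ\varphi_v)$.

Let $\cE$ be the pullback of $\GPin(V)$ to~$\cH$. Let $\mathcal D$ be the derived
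group of the preimage of $\widehat G^{\der}$ in~$\cE$. It is normal in $\cE$, it
lies in the kernel of $N$, and it maps isomorphically onto $\widehat G^{\der}$
because that group is simply connected. Hence $\cE/\mathcal D$ is a central
extension of $\cH/\widehat G^{\der}$ by $\CC^\times$, and
\[
\cE=\cH\times_{\cH/\widehat G^{\der}}\cE/\mathcal D .
\]
Lift $\theta$ to $\widetilde\theta\colon W_K\to\cE/\mathcal D$, and put
$\nu=N\circ\widetilde\theta$. This is an id\`ele class character.

For each $v$, the pair $(\varphi_v,\widetilde\theta|_{W_v})$ is a homomorphism
$W_v\to\cE$. It gives a lift of $r\circ\varphi_v$ to $\GPin(V)$ whose spinor norm
is~$\nu_v$. By Proposition~\ref{prop:deligne},
\[
\prod_v\omega(r\circ\varphi_v)=\prod_v\nu_v(-1)\cdot\prod_v\omega(\eta_v).
\]
The first product on the right is $1$ because $-1\in K^\times$. The second is $1$
because $L(s,\eta)$ is a Dedekind zeta function or a quotient of two of them.
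This proves Theorem~\ref{thmA}.

\subsection{Application to motives}
Let $V$ be a geometric $\ell$-adic representation of $\Gamma_K$ with an invariant
nondegenerate symmetric form. At a finite place let $\omega_v(V)$ be the root
number of its Weil--Deligne representation. Let $h^p_\tau$ be the multiplicity of
the Hodge--Tate weight $p$ at $\tau$, and put $a_\tau=\sum_{p>0}p\,h^p_\tau$. At
an infinite place define
\[
\omega_v(V)=
\begin{cases}
i^{\,d_v}(-1)^{a_\tau} & v\text{ real, given by }\tau,\\
(-1)^{a_\tau+a_{\bar\tau}} & v\text{ complex, given by }\tau\text{ and }\bar\tau,
\end{cases}
\]
where $d_v$ is the dimension of the $(-1)$-eigenspace of~$c_v$. These are the
usual factors when $V$ comes from a motive, and they make sense for every~$V$.

\begin{corollary}\label{cor:galois}
We have $\prod_v\omega_v(V)=1$.
\end{corollary}

\begin{proof}
The product is multiplicative in~$V$. It equals $1$ for permutation
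representations, whose $L$-functions are products of Dedekind zeta functions. So
we may add permutation representations to~$V$. We add trivial lines and, if $K$
has a real place, many copies of $\Ind_{K(i)}^K1$. In this way we arrange that
$\dim V$ is even and at least four, that every $h^0_\tau$ is positive, and that
$h^0_\tau\geq|\tr c_v|$ at the real places.

Let $G$ be the quasi-split special orthogonal group of this dimension attached to
the character $\det V$. Then ${}^LG$ is $\Or(V)$ or $\SO(V)$, according as
$\det V$ is nontrivial or trivial, and $V$ is a geometric representation into
${}^LG$. Since $h^0_\tau>0$, the Hodge--Tate cocharacters are determined up to
$\SO(V)$-conjugacy by their weights.

At a complex place choose any commuting representatives $\mu$ and~$\mu'$. The
resulting parameter has the form $L\oplus L^\vee$, and its root number is
$(\det L)(-1)=(-1)^{a_\tau+a_{\bar\tau}}$.

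At a real place, self-duality gives $h^0_\tau\equiv\dim V\equiv\tr c_v\pmod2$. So
there are integers $b_\pm\geq0$ with sum $h_\tau^0$ and difference
$b_+-b_-=\tr c_v$. Consider the orthogonal parameter
\[
\varphi_v=1^{\oplus b_+}\oplus\sgn^{\oplus b_-}\oplus
\bigoplus_{p>0}\bigl(\Ind_{\CC^\times}^{W_\R}(x/\bar x)^p\bigr)^{\oplus h^p_\tau}.
\]
The involutions $\mu(-1)\varphi_v(j)$ and $c_v$ have the same trace, so they are
conjugate in $\Or(V)$. They are conjugate in $\SO(V)$ because each commutes with a
reflection. Thus $\varphi_v$ matches~$V$. The summands $1$, $\sgn$ and
$\Ind(x/\bar x)^p$ have root numbers $1$, $i$ and $i^{2p+1}$, so
$\omega(\varphi_v)=i^{\,d_v}(-1)^{a_\tau}$.

The corollary now follows from Theorem~\ref{thmA} for the tautological
representation, together with Lemma~\ref{lem:monodromy}.
\end{proof}

Let $X$ be a smooth projective variety over $K$ and let $n$ be even. The
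representation $H^n(X_{\overline K},\Ql)(n/2)$ is geometric by Faltings's
theorem and orthogonal by the hard Lefschetz theorem. So its global root number
is $1$ for every $\ell$. This uses neither the weight-monodromy conjecture nor the
independence of $\ell$ of the local factors.

\subsection{Application to Plancherel measure}
Let $M$ be a Levi subgroup of a reductive group $G$ over a local field~$k$. The
conjecture of \cite{HII} on the Plancherel measure involves the orthogonal
representation
\[
r_M=\Lie(\widehat G)/\Lie\bigl(Z(\widehat M)^{\Gamma_k}\bigr)
\]
of ${}^LM$. Its nonzero weights are the coroots of $G$, so $z_{r_M}$ is the
element $z=\prod_{\alpha>0}\alpha^\vee(-1)$ of the center of~$G$. Let $\sigma$ be
an irreducible representation of $M(k)$ and let $\pi$ be any irreducible
subquotient of its parabolic induction. Then $\chi_\sigma(z)=\chi_\pi(z)$, and
Theorem~\ref{thmC} gives
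\[
\omega(r_M\circ\varphi_\sigma)=\omega(r_M\circ\varphi_0)\,\chi_\pi(z).
\]
In \cite[Section~6.2]{Sch} this formula depends on the expected properties of
$L$-packets. Here it is unconditional.

\end{document}
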